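\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\nr}{\mathrm{nr}}

\title{Chow groups modulo $\ell$ of families of $K3$ and abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
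Let $X$ be a threefold with a nonzero $3$-form, swept out by a non-isotrivial family of $K3$ or abelian surfaces of odd generic Picard number. We show that $CH^2(X)/\ell$ is infinite for every prime $\ell$, over any algebraically closed field of characteristic zero. The result extends to fibre powers, and so to Kuga--Sato varieties of even weight, for congruence and noncongruence groups alike.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic zero, and let $\ell$ be a prime. Write $\Griff^i(X)$ for the group of homologically trivial cycles of codimension $i$ modulo algebraic equivalence. Algebraically trivial cycles form a divisible group and cycle classes form a finitely generated one. Hence $CH^i(X)/\ell$ is finite if and only if $\Griff^i(X)/\ell$ is. Both are finite for divisors and for zero-cycles. In other codimensions, Bloch and Esnault \cite{BE} found that the Griffiths group need not be divisible, and Schoen \cite{Schoen02} that it can be infinite modulo $\ell$.

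Suppose that $X$ has dimension $2r+1\geq 3$ and geometric genus $p_g(X)>0$. When $k=\overline\Q$, the conjectures of Beilinson and Bloch \cite{Bloch} lead one to expect that $\Griff^{r+1}(X)$ is large, and one may ask whether it is infinite modulo every prime. There are two obstacles. One has to find cycles on a given variety, which cannot be deformed or degenerated. One must then prove that they do not become divisible over the algebraic closure, even if $\ell$ is small or is a prime of bad reduction.

\subsection{} We answer this question for a class of varieties covered by $K3$ or abelian surfaces, or by their powers. Let $U$ be a smooth connected curve over $k$, with generic point $\eta$. Let $S\to U$ be a smooth projective morphism whose geometric fibres are $K3$ surfaces or abelian surfaces, and let
$$V\subset H^2(S_{\overline\eta},\Q_\ell(1))$$
be the orthogonal complement of the divisor classes. The family is \emph{non-isotrivial} if $\pi_1(U)$ has infinite image in $\mathrm{GL}(V)$. By the Torelli theorems, this means that its fibres vary in moduli. We call the family \emph{odd} if
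$$\det(-g\mid V)=-1\quad\text{for some } g\in\pi_1(U).$$
Neither condition depends on $\ell$. The family is odd whenever $S_{\overline\eta}$ has odd Picard number (take $g=1$). It is also odd whenever the monodromy group on $V$ contains a reflection.

\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic zero, and let $S\to U$ be a non-isotrivial odd family of $K3$ or abelian surfaces over a curve. Let $r\geq 1$, and let $X$ be a smooth projective variety of dimension $2r+1$ which receives a dominant rational map from the $r$-fold fibre product $S\times_U\dots\times_U S$. If $p_g(X)>0$, then for every prime $\ell$ the groups
$$CH^{r+1}(X)/\ell,\qquad \Griff^{r+1}(X)/\ell,\qquad H^{2r+1}_{\nr}(X,\Z/\ell)$$
are infinite.
\end{theorem}

The family is not assumed to be general, and nothing is assumed about its reduction at $\ell$. For instance, let $X\subset\mathbb P^3\times\mathbb P^1$ be a smooth hypersurface of bidegree $(4,d)$ with $d\geq 3$. The theorem applies as soon as $X\to\mathbb P^1$ has two non-isomorphic smooth fibres, one of which has Picard number one. Here are two general cases.

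\begin{corollary}\label{cor:main}
The three groups of Theorem \ref{thm:main} are infinite for every prime $\ell$ in each of the following situations.
\begin{enumerate}
\item $X$ is a threefold of Kodaira dimension one with $p_g(X)>0$, and the minimal model of the geometric generic fibre of its Iitaka fibration is non-isotrivial and has odd Picard number.
\item $X$ is a smooth projective model of the $2r$-fold fibre power of a non-isotrivial elliptic scheme over a curve, and $p_g(X)>0$. This includes the Kuga--Sato variety over $\overline\Q$ of any torsion-free subgroup of finite index in $\mathrm{SL}_2(\Z)$ which has a nonzero cusp form of weight $2r+2$.
\end{enumerate}
\end{corollary}

Earlier results modulo $\ell$ concern abelian threefolds and varieties related to them. For the cube of the Fermat cubic over $\overline\Q$, the group $CH^2/\ell$ is infinite when $\ell\equiv 1\bmod 3$ by Schoen \cite{Schoen02}, and when $\ell>5$ by Scavia \cite{Scavia}. For a very general principally polarized abelian threefold, it is infinite for almost all $\ell$ by Rosenschon--Srinivas \cite{RS}, and for all $\ell$ by Totaro \cite{Totaro}; see \cite{Diaz} for products. For Kuga--Sato varieties over modular and Shimura curves, Schoen \cite{Schoen86}, Besser \cite{Besser} and Lilienfeldt \cite{Lilienfeldt} proved that the Griffiths group has infinite rank. Infinite rank does not exclude divisibility, and those proofs rest on complex multiplication, which is not available for an arbitrary family.

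We show that if one of the groups in the theorem were finite, then cycles in the fibres of the reduction of $X$ at an auxiliary prime $p$ would have Abel--Jacobi invariants of uniformly bounded order. The Tate conjecture for divisors and Chebotarev's theorem turn this bound into the splitting of an extension of local systems on $U$. A form of top degree prevents that splitting.

Several ideas are borrowed. Detecting non-divisibility at the generic point by $\ell$-adic Hodge theory goes back to \cite{BE}, in the case of good ordinary reduction; see also \cite{FKW}. Schoen \cite{Schoen99} used the Tate conjecture and Chebotarev's theorem to produce cycles over finite fields with Abel--Jacobi invariants of large order. Divisor classes forced by parity in characteristic $p$ are lifted to characteristic zero in \cite{BHT,LL}. Oddness is what provides such classes here, and we do not treat families that are not odd.

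\bigskip

\noindent\textbf{Outline of the paper.} Section \ref{sec:generic} contains two statements on cohomology at the generic point, valid for any variety. Section \ref{sec:proof} combines them with reduction modulo $p$ to prove Theorem \ref{thm:main} and its corollary.

\bigskip

\noindent\textbf{Notation.} We fix $\ell$ and $r\geq 1$, and put $n=2r+1$. For a $\Z_\ell$-module $M$ we put $M_\Q=M\otimes_{\Z_\ell}\Q_\ell$. For a smooth variety $Z$ of dimension $n$ over $k$ we put
$$H(Z)=H^n(Z,\Z_\ell(r+1)).$$
A class is \emph{algebraic} if it is a $\Z_\ell$-linear combination of classes of subvarieties. We regard $\Sym^rV$ as the space of symmetric tensors in $V^{\otimes r}$; it is spanned by the tensors $v^{\otimes r}$.

\section{Cohomology at the generic point}\label{sec:generic}

In this section $k$ is isomorphic to $\C$, and $X$ is a smooth projective connected variety of dimension $n$ over $k$. We attach to $X$ two modules $P(X)\subset A(X)$. We relate the larger one to the groups of Theorem \ref{thm:main}, and the smaller one to forms of top degree.

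\subsection{} Put
$$\widehat H(X)=\varprojlim_m H^n\big(k(X),\Z/\ell^m(r+1)\big),$$
and let $P(X)$ be the image of $H(X)$ in $\widehat H(X)$. For a closed subset $Z\subsetneq X$ there is an exact sequence
$$H(X)\longrightarrow H(X\setminus Z)\stackrel{\partial}{\longrightarrow}H_{2r}(Z)\longrightarrow H_{2r}(X),$$
where $H_{2r}(Z)=H^{n+1}_Z(X,\Z_\ell(r+1))$ is the homology of $Z$.

Let $z$ be a homologically trivial $r$-cycle with coefficients in $\Z_\ell$. Choose $Z$ containing its support, and $\beta\in H(X\setminus Z)$ with $\partial\beta=[z]$. The image $\psi(z)$ of $\beta$ in $\widehat H(X)/P(X)$ does not depend on these choices, and $\psi$ is $\Z_\ell$-linear. We define $A(X)\subset\widehat H(X)$ as the preimage of the image of $\psi$. Thus $A(X)$ consists of the restrictions to the generic point of all classes $\beta\in H(X\setminus Z)$, for varying $Z$, such that $\partial\beta$ is algebraic.

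If $X$ is defined over a subfield $k_0$ with algebraic closure $k$, then $\psi$ commutes with $\Gal(k/k_0)$. So $P(X)$ and $A(X)$ are Galois-stable, and each element of $A(X)/P(X)$ is fixed by an open subgroup.

\begin{proposition}\label{prop:A}
\leavevmode
\begin{enumerate}
\item If $\Griff^{r+1}(X)/\ell$ or $H^n_{\nr}(X,\Z/\ell)$ is finite, then $A(X)$ is a finitely generated $\Z_\ell$-module.
\item Let $X'\dashrightarrow X$ be a dominant rational map, with $X'$ smooth projective of dimension $n$, and let $\Gamma$ be its graph. The corestriction $\widehat H(X')\to\widehat H(X)$ is compatible with $\Gamma_*:H(X')\to H(X)$, and sends $A(X')$ into $A(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By comparison with singular homology and flatness of $\Z_\ell$, a homologically trivial cycle with coefficients in $\Z_\ell$ is a $\Z_\ell$-linear combination of homologically trivial integral cycles. An algebraically trivial cycle has zero class in $H_{2r}(Z)$ for some $Z$ of dimension $r+1<n$, so $\psi$ kills it. Hence $\psi$ induces a surjection
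$$\Griff^{r+1}(X)\otimes\Z_\ell\longrightarrow A(X)/P(X).$$

Suppose that $\Griff^{r+1}(X)/\ell$ is finite. Then $A(X)=A_0+\ell A(X)$ for some finitely generated submodule $A_0$, and so $A(X)=A_0+\ell^mA(X)$ for all $m$. Give $\widehat H(X)$ its topology as a limit of discrete groups. Then $A_0$ is dense in $A(X)$. It is also compact, hence closed, so $A(X)=A_0$.

Suppose that $H^n_{\nr}(X,\Z/\ell)$ is finite. An element of $A(X)$ extends to the complement of a closed subset of codimension $r+1\geq 2$, so it lies in $\varprojlim_m H^n_{\nr}(X,\Z/\ell^m(r+1))$. By the norm residue theorem \cite{Voevodsky}, $H^n_{\nr}(X,\Z/\ell^m)$ is the $\ell^m$-torsion of $H^n_{\nr}(X,\Q_\ell/\Z_\ell)$. The limit is therefore the Tate module of a group with finite $\ell$-torsion, and is finitely generated. This proves (1).

For (2), choose a smooth projective $X''$ with a birational morphism $a:X''\to X'$ such that the induced map $b:X''\to X$ is a morphism. Then $\Gamma_*=b_*a^*$, and $b_*$ is the trace over the open set where $b$ is finite \'etale. This gives the compatibility. Let $\beta\in H(X'\setminus Z')$ satisfy $\partial\beta=[z]$. Then $\partial a^*\beta$ is the class of the refined pullback $a^!z$, a cycle on $a^{-1}(Z')$ \cite[19.2]{Fulton}. Choose a closed subset $Z\subsetneq X$ containing $b(a^{-1}(Z'))$, outside which $b$ is finite \'etale. The class $b_*a^*\beta\in H(X\setminus Z)$ has boundary $[b_*a^!z]$, which is algebraic.
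\end{proof}

\subsection{} The next proposition shows in particular that $P(X)_\Q\neq 0$ for every $\ell$ when $p_g(X)>0$.

\begin{proposition}\label{prop:P}
Let $X'$ be a smooth projective variety of dimension $n$, let $Y\subset X'$ be a dense open subset, and let $\Theta\in CH^n(X'\times X)\otimes\Q$. Assume that $\Theta_*:H^0(X',\Omega^n)\to H^0(X,\Omega^n)$ is nonzero. Then the following composite is nonzero:
$$H^n_c(Y,\Q_\ell(r+1))\longrightarrow H(X')_\Q\stackrel{\Theta_*}{\longrightarrow}H(X)_\Q\longrightarrow P(X)_\Q .$$
\end{proposition}

For the proof, identify $k$ with $\overline\Q_\ell$ and let $C$ be its completion. All the data are defined over a finite extension $L$ of $\Q_\ell$. We drop the twist by $r+1$. For an $\ell$-adic representation $M$ of $\Gal(k/L)$, put $\mathrm D(M)=(M\otimes C(n))^{\Gal(k/L)}$. The functor $\mathrm D$ is left exact.

\begin{fact}\label{fact:HT}
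Let $Z$ be a smooth projective variety over $L$.
\begin{enumerate}
\item \textup{(\cite{Faltings})} There is an isomorphism $\mathrm D(H^n(Z_k,\Q_\ell))\simeq H^0(Z,\Omega^n)$, compatible with correspondences.
\item \textup{(\cite[\S3]{ScholzeSurvey})} The Leray spectral sequence of the completed structure sheaf $\widehat\cO$, from the pro-\'etale site of $Z_C$ to its \'etale site, is Galois-equivariant and reads
$$H^i(Z,\Omega^j)\otimes_LC(-j)\Longrightarrow H^{i+j}(Z_k,\Q_\ell)\otimes C .$$
\end{enumerate}
\end{fact}

Let $h:H^n(X,\Q_\ell)\otimes C\to H^0(X_C,\Omega^n)(-n)$ be the edge map of this spectral sequence.

\begin{lemma}\label{lem:HT}
Let $\alpha\in H^n(X,\Z_\ell)$. Assume that for every $m$ the reduction of $\alpha$ modulo $\ell^m$ vanishes on some dense Zariski open subset. Then $h(\alpha)=0$.
\end{lemma}

\begin{proof}
The analytic space of $X_C$ has an open subspace isomorphic to a closed polydisc. It therefore has one isomorphic to the torus $\T=\mathrm{Spa}(R[1/\ell],R)$, where $R=\cO_C\langle T_1^{\pm1},\dots,T_n^{\pm1}\rangle$. A form which vanishes on $\T$ is zero. So it suffices to show that $\alpha$ has zero image in the pro-\'etale cohomology group $H^n(\T,\widehat\cO)$.

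For $f\in R$ of Gauss norm $1$, put $R_f=R\langle 1/f\rangle$ and $\T_f=\{|f|=1\}\subset\T$. Let $R_{f,\infty}$ be the $\ell$-adic completion of $R_f[T_1^{1/\ell^\infty},\dots,T_n^{1/\ell^\infty}]$, with its action of $\Delta=\Z_\ell^n$. It defines an affinoid perfectoid $\Delta$-cover of $\T_f$. By \cite[Lemma 4.10 and proof of Lemma 5.6]{Scholze}, the natural maps
$$H^n(\Delta,R_{f,\infty})\to H^n(\T_f,\widehat\cO^+),\qquad H^n(\Delta,R_{f,\infty}/\ell^m)\to H^n(\T_f,\widehat\cO^+/\ell^m)$$
are almost isomorphisms. In particular their kernels and cokernels are killed by $\ell$. Moreover $R_{f,\infty}$ is the direct sum of $R_f$ and of the completed span of the monomials with non-integral exponents. The first summand has $H^n(\Delta,R_f)=R_f$. The cohomology of the second is killed by $\zeta_\ell-1$, as one sees on the Koszul complex \cite[Lemma 5.5]{Scholze}.

Choose $\xi\in H^n(\Delta,R_{1,\infty})$ with the same image as $\ell\alpha$ in $H^n(\T,\widehat\cO^+)$, and let $\xi_0\in R$ be its component in the first summand. We have to prove that $\xi_0=0$. Fix $m$, and let $Z\subsetneq X$ be a closed subset outside which $\alpha$ vanishes modulo $\ell^m$. Some $f\in R$ of norm $1$ vanishes on $Z\cap\T$, and then $\T_f$ does not meet $Z$. Thus $\xi$ has zero image in $H^n(\T_f,\widehat\cO^+/\ell^m)$, so $\ell\xi_0$ has zero image in $R_f/\ell^m$. The map $R/\ell^m\to R_f/\ell^m$ is injective because the Gauss norm is multiplicative. Hence $\ell\xi_0\in\ell^mR$ for all $m$, and $\xi_0=0$.
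\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:P}]
Let $N$ be the kernel of $H^n(X,\Q_\ell)\to P(X)_\Q$. It is Galois-stable, and $N\otimes C\subset\ker h$ by Lemma \ref{lem:HT}. By Fact \ref{fact:HT}(2), $\ker h$ is a successive extension of modules $C(-j)$ with $j<n$. As $C(i)$ has no nonzero invariants for $i\neq0$, we get $\mathrm D(N)=0$.

Let $I$ be the image of $H^n_c(Y,\Q_\ell)$ in $H^n(X',\Q_\ell)$. By \cite[8.2.7]{HodgeIII}, $I$ is the kernel of the pullback to a resolution of $X'\setminus Y$. This resolution has dimension less than $n$, so Fact \ref{fact:HT}(1) shows that $\mathrm D(I)$ is the whole space of $n$-forms on the model of $X'$ over $L$. If $\Theta_*I$ were contained in $N$, the action of $\Theta$ on these forms would factor through $\mathrm D(N)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollary}\label{sec:proof}

We keep the assumptions of Theorem \ref{thm:main}, and write $Y\to U$ for the $r$-fold fibre power of $S\to U$. Griffiths groups do not change under extensions of algebraically closed fields, by the theory of Chow varieties. Neither does unramified cohomology \cite[Theorem 4.4.1]{CT}. We may therefore replace $k$ by any algebraically closed field containing a finitely generated field of definition of the data. We will only use fields isomorphic to $\C$.

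\subsection{} Let $G\subset\mathrm O(V)$ be the Zariski closure of the image of $\pi_1(U)$, and let $G^0$ be its neutral component.

\begin{lemma}\label{lem:monodromy}
Over $\overline\Q_\ell$ there is an orthogonal decomposition $V=V_1\oplus\dots\oplus V_e$, with $\dim V_i\geq3$, such that $G^0=\prod_i\mathrm{SO}(V_i)$ and
$$G^-=\Big\{(g_i)\in\prod_i\mathrm O(V_i)\ :\ \det(-g_i)=-1\text{ for all }i\Big\}$$
is a connected component of $G$. In particular $G$ is reductive, and $G^0$ has finite index in its normalizer in $\mathrm O(V)$.
\end{lemma}

\begin{proof}
We work over $\C$. Let $V_B$ be the transcendental part of $H^2(S_t,\Q)$ at a Hodge generic point $t$, and let $E$ be its algebra of Hodge endomorphisms. By Zarhin \cite{Zarhin}, $E$ is a totally real or CM field, embedded in $\C$ by its action on $H^{2,0}$. If $E$ is totally real, the intersection form is the trace of a symmetric $E$-bilinear form, and the Hodge group of $V_B$ is $\mathrm{Res}_{E/\Q}\mathrm{SO}_E(V_B)$.

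Under parallel transport an element of $E$ remains a Hodge endomorphism, and its eigenvalue on $H^{2,0}$ is constant. Hence the monodromy commutes with $E$. Choose $g$ in the topological monodromy group with $\det(-g)=-1$. Then $\det_E(-g)$ has norm $-1$. So $E$ is not CM, and $\det_E(-g)=-1$ because $g$ is an isometry.

Let the $V_i$ be the eigenspaces of $E$, and $m$ their dimension. By \cite[Theorem 1]{Andre}, $G^0$ comes from a normal $\Q$-subgroup of the derived Hodge group. It is nontrivial because the family is non-isotrivial, so $m\geq3$. If $m\neq4$, the Hodge group is almost $\Q$-simple, so $G^0=\prod\mathrm{SO}(V_i)$. If $m=4$, the set of simple factors of $G^0$ is stable under $\Gal(\overline\Q/\Q)$, which permutes the $V_i$ transitively. It is also stable under $g$, which exchanges the two factors of each $\mathrm{SO}(V_i)$. The same conclusion follows. Finally $G^-=gG^0$, and an isometry which normalizes $G^0$ permutes the $V_i$.
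\end{proof}

\begin{lemma}\label{lem:fixed}
There is a morphism of $\Q_\ell$-varieties $q:G^-\to\mathrm{End}(V)$ with the following properties.
\begin{enumerate}
\item The image of $q(g)$ is fixed pointwise by $g$.
\item If $g\in G^-(\Q_\ell)$ preserves a lattice, then $q(g)$ maps this lattice into itself.
\item The union of the images of the $q(g)$, for $g\in G^-(\overline\Q_\ell)$, is Zariski dense in $V\otimes\overline\Q_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
An isometry $g_i$ with $\det(-g_i)=-1$ has the eigenvalue $1$. So for $g\in G^-$ we can write $\det(T-g)=(T-1)^eQ_g(T)$. Put $q(g)=Q_g(g)$; then (2) is clear. If $Q_g(1)\neq0$, the fixed space of $g$ has dimension $e$ and is the image of $q(g)$.

Let $v=\sum v_i$, with every $v_i\in V_i$ non-isotropic. Let $g_i$ fix $v_i$ and act as $-1$ on its orthogonal complement in $V_i$. Then $g=(g_i)$ lies in $G^-$, fixes $v$, and has $Q_g(1)\neq0$. This gives (3). It also shows that (1) holds on a nonempty open subset of the irreducible variety $G^-$, hence everywhere.
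\end{proof}

\subsection{}\label{sub:setup} We now fix models. The projector of $H^*(S_{\overline\eta})$ onto $V$ is induced by a correspondence over $k(U)$ \cite[\S7.2]{KMP}. Take its $r$-th tensor power and symmetrize. After shrinking $U$ we obtain a relative correspondence
$$\epsilon\in CH^{2r}(Y\times_UY)\otimes\Q$$
which acts on the cohomology of each fibre as the projector onto $\Sym^rV$.

Choose a smooth projective variety $X'$ containing $Y$ as a dense open subset. Choose $u\in U(k)$, and put $D=Y_u$ and $X^\circ=X'\setminus D$. From now on we replace $U$ by $U\setminus\{u\}$. Thus $U$ is affine, and $D$ is a smooth divisor of $X'$ disjoint from $Y$. Transport along a path from $t$ to $u$ shows that $H_{2r}(Y_t)$ and $H_{2r}(D)$ have the same image in $H_{2r}(X')$. Hence for every $t\in U(k)$ the residue map
\begin{equation}\label{eq:residue}
H(X^\circ\setminus Y_t)\longrightarrow H^{2r}(Y_t,\Z_\ell(r))
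\end{equation}
is surjective.

Spread all this out over a finitely generated subring of $k$ in which $2\ell$ is invertible. By \cite{Cassels}, this ring embeds in $\Z_p$ for some prime $p$. So we may assume that $k=\overline\Q_p$ with $p\nmid2\ell$, that the map $X'\dashrightarrow X$ is defined over $\Q_p$, and that there are models over $\Z_p$ such that:
\begin{itemize}
\item $X$, $X'$ and $D$ are smooth and projective, and $Y$ is open in $X^\circ$;
\item $S\to U$ is a smooth projective family of $K3$ or abelian surfaces;
\item $U$ is the complement of an \'etale divisor in a smooth projective curve with geometrically connected fibres.
\end{itemize}
Let $\cH$ and $\cR$ be the lisse sheaves on $U_{\Z_p}$ with stalks $H^2(S_t,\Z_\ell(1))$ and $H^{2r}(Y_t,\Z_\ell(r))$. They are torsion-free, and $\cH^{\otimes r}\subset\cR$. If $t\in U(\overline\Z_p)$ lifts $\overline x\in U(\overline\F_p)$, we identify the stalks at $t$ and $\overline x$ of any lisse sheaf on $U_{\Z_p}$.

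\begin{fact}\label{fact:p}
\leavevmode
\begin{enumerate}
\item \textup{(\cite[XIII]{SGA1})} For a lisse $\Z_\ell$-sheaf on $U_{\Z_p}$, the groups $\pi_1(U_k)$ and $\pi_1(U_{\overline\F_p})$ have the same image in the automorphism group of a stalk.
\item \textup{(\cite{Tate,MP})} Let $x$ be a closed point of $U_{\F_p}$, with geometric Frobenius $F_x$. Every element of $\cH_{\overline x}$ fixed by $F_x$ lies in $NS(S_{\overline x})\otimes\Z_\ell$.
\end{enumerate}
\end{fact}

Statement (1) is the specialization theorem for tame covers; tameness is automatic by Abhyankar's lemma. Statement (2) is the Tate conjecture for abelian surfaces, and for $K3$ surfaces in odd characteristic. It holds with integral coefficients because, by the Kummer sequence, $NS\otimes\Z_\ell$ is always saturated in $H^2(\,\cdot\,,\Z_\ell(1))$.

\begin{lemma}\label{lem:lift}
Let $\overline x\in U(\overline\F_p)$, and let $v\in\cH_{\overline x}$ be the class of a line bundle $\mathcal L$ on $S_{\overline x}$. Then $\overline x$ has a lift $t\in U(\overline\Z_p)$ such that $v$ is algebraic on the $k$-variety $S_t$.
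\end{lemma}

\begin{proof}
By saturation, it is enough to make a nonzero multiple of $v$ algebraic. If the component of $v$ in $V$ is zero, then $v$ is in the span of the divisor classes of $S_{\overline\eta}$, and any lift works. Assume that this component is nonzero. Twisting by a relatively ample bundle, we may also assume that $\mathcal L$ is ample.

Let $W=W(\overline\F_p)$, and let $W[[y]]$ be the completed local ring of $U_W$ at $\overline x$. In the $K3$ case, the locus over which $\mathcal L$ deforms is defined by a single equation $f\in(p,y)$ \cite[1.5, 1.6]{DeligneK3}. In the abelian case, choose an origin over $W[[y]]$. The same then holds for the polarization defined by $\mathcal L$ \cite[Theorem 2.3.3]{Oort}. In both cases, by Grothendieck's existence theorem, $2v$ is the class of a line bundle over $W[[y]]/(f)$.

Suppose that $p$ divides $f$. Then $2v$ is a divisor class on the geometric generic fibre in characteristic $p$, so it is fixed by an open subgroup of $\pi_1(U_{\overline\F_p})$. By Fact \ref{fact:p}(1), its component in $V$ is fixed by $G^0$. This contradicts Lemma \ref{lem:monodromy}.

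So, by Weierstrass preparation, $f$ has a zero $t$ in the maximal ideal of a finite extension of $W$. The class $2v$ is algebraic on the fibre at $t$, and is not in the span of the divisor classes of $S_{\overline\eta}$. Hence $t$ does not lie over the generic point of $U_{\Q_p}$; that is, $t$ is algebraic over $\Q_p$.
\end{proof}

\subsection{} For a dense open subset $O\subset X'$ and $\beta\in H(O)$, let $\widehat\beta\in\widehat H(X)$ be the corestriction of the restriction of $\beta$ to the generic point.

The graph of $Y\to U$ and $D\times U$ are disjoint smooth relative divisors in $X'\times U$. So the groups $H(X^\circ\setminus Y_t)$ are the stalks of a lisse sheaf $\cE$ on $U_{\Z_p}$. As \eqref{eq:residue} is surjective, the Gysin sequence gives an exact sequence
\begin{equation}\label{eq:gysin}
H(X^\circ)\longrightarrow\cE\longrightarrow\cR\longrightarrow0,
\end{equation}
whose first term is pulled back from $\mathrm{Spec}\,\Z_p$. At a point $t\in U(k)$, the kernel of the first arrow consists of classes that vanish on $X^\circ\setminus Y_t$. It is therefore killed by $\beta\mapsto\widehat\beta$.

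Note also that $P(X)_\Q$ is a quotient of $H(X)_\Q$. So it is an unramified representation of $\Gal(k/\Q_p)$, pure of weight $-1$. The point of the next statement is that a single lattice serves for all closed points.

\begin{proposition}\label{prop:uniform}
Assume that $A(X)$ is finitely generated. There exist a Galois-stable lattice $\Lambda\subset P(X)_\Q$ and an equivariant map $\lambda:H(X^\circ)\to\Lambda$ with the following properties.
\begin{enumerate}
\item For $\gamma\in H(X')$, the element $\lambda(\gamma|_{X^\circ})$ is the image of $\widehat\gamma$ in $P(X)_\Q$.
\item Pushing out \eqref{eq:gysin} along $\lambda$ gives an exact sequence of lisse sheaves on $U_{\Z_p}$
$$0\longrightarrow\Lambda\longrightarrow\cF\longrightarrow\cR\longrightarrow0 .$$
\item For every closed point $x$ of $U_{\F_p}$ and every $v\in\cH_{\overline x}$ fixed by $F_x$, the tensor $v^{\otimes r}$ has a lift to $\cF_{\overline x}$ which is fixed by $F_x$.
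\end{enumerate}
\end{proposition}

\begin{proof}
For a finite subset $\Sigma\subset U(k)$, consider the classes in $H(X^\circ\setminus\bigcup_{t\in\Sigma}Y_t)$ whose residue along each $Y_t$ is algebraic. Let $M$ be the direct limit of these groups over $\Sigma$, and put
$$B=A(X)+\{\widehat\beta:\beta\in M\}\subset\widehat H(X).$$
If $\beta\in M$ has zero residue along $D$, then its boundary in $X'$ is algebraic, so $\widehat\beta\in A(X)$ by Proposition \ref{prop:A}(2). Thus $B/A(X)$ is a Galois subquotient of $H^{2r}(D,\Z_\ell(r))$. In particular $B$ is finitely generated.

Let $\phi\in\Gal(k/\Q_p)$ lift the geometric Frobenius. Its eigenvalues on $(A(X)/P(X))_\Q$ are roots of unity. Those on $(B/A(X))_\Q$ have weight $0$, and those on $P(X)_\Q$ have weight $-1$. So there is a unique projection $\rho:B_\Q\to P(X)_\Q$ commuting with $\phi$. Put
$$\Lambda=\rho(B),\qquad\lambda(\beta)=\rho(\widehat\beta).$$
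Since $H(X^\circ)$ and $P(X)_\Q$ are unramified, $\Lambda$ is Galois-stable and $\lambda$ is equivariant. Property (1) is clear. Property (2) holds because $\lambda$ kills the kernel of the first arrow of \eqref{eq:gysin}.

We turn to (3). For all $d\geq1$, the operator $F_x^d-1$ is invertible on $\Lambda_\Q$. So an element $w\in\cR_{\overline x}$ fixed by $F_x^d$ has a unique lift $s(w)\in(\cF_{\overline x})_\Q$ fixed by $F_x^d$. This lift is linear in $w$, and does not change if $d$ is replaced by a multiple. By Fact \ref{fact:p}(2), it suffices to prove that
$$s(v^{\otimes r})\in\cF_{\overline x}\quad\text{for all }v\in NS(S_{\overline x})\otimes\Z_\ell .$$
A single power of $F_x$ fixes all these $v$, so $s(v^{\otimes r})$ is continuous in $v$. We may therefore assume that $v$ is the class of a line bundle.

Take $t$ as in Lemma \ref{lem:lift}. Choose $\beta\in\cE_t=H(X^\circ\setminus Y_t)$ with residue $v^{\otimes r}$, and let $\overline\beta$ be its image in $\cF_t$. The residue is algebraic, so $\widehat\beta\in B$. Hence
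$$\beta'=\overline\beta-\rho(\widehat\beta)$$
is a lift of $v^{\otimes r}$ to $\cF_t$. Choose $m\geq1$ such that $\phi^m$ fixes $t$ and $v$. Then $\phi^m\beta-\beta$ is the restriction of some $\gamma\in H(X^\circ)$, and
$$\phi^m\overline\beta-\overline\beta=\lambda(\gamma)=\rho(\phi^m\widehat\beta-\widehat\beta)=\phi^m\rho(\widehat\beta)-\rho(\widehat\beta).$$
So $\phi^m$ fixes $\beta'$. But $\phi^m$ acts on $\cF_t=\cF_{\overline x}$ as a positive power of $F_x$. Therefore $s(v^{\otimes r})=\beta'$, which is integral.
\end{proof}

\subsection{} We now let $x$ vary.

\begin{proposition}\label{prop:split}
In the situation of Proposition \ref{prop:uniform}, fix $t\in U(\overline\Z_p)$, and let $F\subset(\cF_t)_\Q$ be the preimage of $\Sym^rV$. Then the following extension of $\pi_1(U_k,t)$-modules splits:
$$0\longrightarrow\Lambda_\Q\longrightarrow F\longrightarrow\Sym^rV\longrightarrow0 .$$
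\end{proposition}

\begin{proof}
By Fact \ref{fact:p}(1) we may replace $\pi_1(U_k)$ by $\overline\Pi=\pi_1(U_{\overline\F_p})$, which is a normal subgroup of $\Pi=\pi_1(U_{\F_p})$. The group $\Pi$ acts on $V$ by isometries which normalize $G^0$. By Lemma \ref{lem:monodromy}, the set $\Pi^-$ of elements acting through $G^-$ is open in $\Pi$.

Fix $w\in V\cap\cH_t$. For $g\in\Pi^-$, the vector $q(g)w$ lies in $\cH_t$ and is fixed by $g$, by Lemma \ref{lem:fixed}. Consider the set of $g\in\Pi^-$ such that $(q(g)w)^{\otimes r}$ has a lift to $\cF_t$ fixed by $g$. It is closed in $\Pi^-$, because $\cF_t$ is compact. By Proposition \ref{prop:uniform}(3), it contains every conjugate of a Frobenius element that lies in $\Pi^-$. By Chebotarev's theorem it is all of $\Pi^-$.

Elements of $\overline\Pi$ act trivially on $\Lambda$, so if they fix one lift they fix all of them. Hence every $g\in\overline\Pi\cap\Pi^-$ has the following property:
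\begin{equation}\label{eq:fix}
g\text{ fixes every lift of }(q(g)w)^{\otimes r}\text{ to }F,\text{ for all }w\in V.
\end{equation}

Let $\widetilde G$ be the Zariski closure of the image of $\overline\Pi$ in $\mathrm{GL}(F)\times\mathrm{GL}(V)$. It surjects onto $G$. Let $K$ be the kernel and $\widetilde G^-$ the preimage of $G^-$. As $\widetilde G^-$ is a union of components, the image of $\overline\Pi\cap\Pi^-$ is Zariski dense in it. After choosing a linear section of $F\to\Sym^rV$, property \eqref{eq:fix} is a polynomial identity in $g$ and $w$. So it holds on all of $\widetilde G^-$, over $\overline\Q_\ell$.

Let $\kappa\in K(\overline\Q_\ell)$. Apply \eqref{eq:fix} to $g$ and to $\kappa g$, which have the same image in $G^-$. We find that $\kappa$ fixes every lift of every $(q(g)w)^{\otimes r}$. These tensors span $\Sym^rV\otimes\overline\Q_\ell$ by Lemma \ref{lem:fixed}(3), so $\kappa=1$. Thus $\widetilde G\simeq G$ is reductive, and $F$ is semisimple.
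\end{proof}

\subsection{} It remains to compare Propositions \ref{prop:split} and \ref{prop:P}. We do this with tubes over loops, as in \cite{Schnell}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that one of the three groups is finite. The first is finite if and only if the second is, so $A(X)$ is finitely generated by Proposition \ref{prop:A}(1). Proposition \ref{prop:split} then gives a retraction $\sigma:F\to\Lambda_\Q$ which is invariant under $\pi_1(U_k,t)$.

Identify $k$ with $\C$, and use singular homology with coefficients in $\Q_\ell$. By duality, $H^n_c(Y)=H_n(Y)$ and $(\cE_t)_\Q=H_n(X',D\cup Y_t)$. Up to sign, the residue of a relative cycle is the part of its boundary that lies in $Y_t$. For a loop $g$ at $t$ and $w\in H_{2r}(Y_t)$, let $\tau_g(w)\in H_n(Y,Y_t)$ be the tube swept out by $w$ along $g$. To transport a relative cycle along $g$, one adds to it the tube swept out by its boundary. So if $\beta\in H_n(X',D\cup Y_t)$ has boundary $w$ in $Y_t$, then
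\begin{equation}\label{eq:tube}
g\beta-\beta=\tau_g(w)\quad\text{in }H_n(X',D\cup Y_t).
\end{equation}

The affine curve $U$ retracts onto a bouquet of loops $g_1,\dots,g_b$. Hence $(w_i)\mapsto\sum\tau_{g_i}(w_i)$ is an isomorphism from $H_{2r}(Y_t)^b$ to $H_n(Y,Y_t)$. Under it, $H_n(Y)\to H_n(Y,Y_t)$ becomes the map
$$H_n(Y)\longrightarrow H_1(U,\cR_\Q)\subset H_{2r}(Y_t)^b$$
of the Leray spectral sequence, which commutes with the relative correspondence $\epsilon$.

Let $\gamma\in\epsilon_*H_n(Y)$. Its image in $H_n(Y,Y_t)$ is $\sum\tau_{g_i}(w_i)$ with all $w_i\in\Sym^rV$. By \eqref{eq:residue}, we can choose relative cycles $\beta_i$ with boundary $w_i$ in $Y_t$. Let $\overline\beta_i\in F$ be their images. By \eqref{eq:tube} we have $\lambda(\gamma)=\sum(g_i\overline\beta_i-\overline\beta_i)$ in $F$. Applying $\sigma$ gives $\lambda(\gamma)=0$.

Let $\Gamma$ be the graph of $X'\dashrightarrow X$, and let $\overline\epsilon$ be the closure in $X'\times X'$ of a cycle representing $\epsilon$. Since $Y\times_UY$ is closed in $Y\times X'$, the actions of $\epsilon$ on $H_n(Y)$ and of $\overline\epsilon$ on $H_n(X')$ are compatible. By Propositions \ref{prop:uniform}(1) and \ref{prop:A}(2), we have shown that the composite
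$$H^n_c(Y,\Q_\ell(r+1))\longrightarrow H(X')_\Q\xrightarrow{\ \Gamma_*\overline\epsilon_*\ }H(X)_\Q\longrightarrow P(X)_\Q$$
is zero.

On the other hand, $\overline\epsilon_*$ is the identity on $H^0(X',\Omega^n)$. Indeed, over $U$ a form of top degree is a section of the tensor product of $\Omega^1_U$ with the line bundle with fibres $H^{2r,0}(Y_t)$. The correspondence $\epsilon$ acts fibrewise, and $H^{2r,0}(Y_t)=H^{2,0}(S_t)^{\otimes r}$ lies in the image of this projector. Moreover $\Gamma_*:H^0(X',\Omega^n)\to H^0(X,\Omega^n)$ is surjective, and its target is nonzero. This contradicts Proposition \ref{prop:P} for $\Theta=\Gamma\circ\overline\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In (1), the generic fibre of the Iitaka fibration has Kodaira dimension zero and carries a nonzero $2$-form. So its minimal model is geometrically a $K3$ surface or an abelian surface. It spreads out to a family $S\to U$ birational to $X$. The second Betti number is $22$ or $6$, so $\dim V$ is odd and the family is odd.

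In (2), let $S$ be the fibre square of the elliptic scheme. It is non-isotrivial and its generic Picard number is $3$, so Theorem \ref{thm:main} applies. For a Kuga--Sato variety, the forms of top degree are the cusp forms of weight $2r+2$.
\end{proof}

\end{document}
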